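# Non-genericity of Nariai Asymptotics and the Threshold of de Sitter Expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Nariai spacetime is the reason why the cosmic no-hair conjecture is stated only for generic data. We prove that on any closed three-manifold, the vacuum data with positive cosmological constant whose development has an observer with Nariai asymptotics form a meagre set. No symmetry or smallness is assumed. Near Nariai itself, an open and dense set of data expands to a smooth compact conformal boundary, collapses entirely, or forms finitely many subextremal black holes, whose number can be arbitrarily large. If the length of the Nariai circle is not a multiple of $2\pi$, the threshold of future completeness has codimension one, and asymptotically de Sitter solutions are open and dense among the complete ones.

## 1. Introduction

We consider the Einstein vacuum equations in $3+1$ dimensions with positive cosmological constant, normalized to
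$$\operatorname{Ric}g=g.\tag{1.1}$$
Friedrich [Fr1] proved that de Sitter space is stable, and Ringström [Ri] treated all dimensions. Leimbacher [Le] recently gave a new proof and showed that the perturbed metrics have a Fefferman–Graham expansion at the conformal boundary. These theorems apply once a solution is close to de Sitter space. The cosmic no-hair conjecture, as formulated by Andréasson and Ringström [AR], asserts that a *generic* future causally geodesically complete solution looks like de Sitter space to every late observer.

Genericity is needed because of the Nariai solution
$$g_N=-dT^2+\cosh^2T\,dx^2+g_{\mathbb S^2}\quad\text{on }\mathbb R\times(\mathbb R/L\mathbb Z)\times\mathbb S^2,\tag{1.2}$$
which is complete although its spheres never expand. Its linear instability goes back to Ginsparg and Perry [GP]. Beyer [Be1] proposed that Nariai asymptotics is non-generic among vacuum solutions, and verified this in the spatially homogeneous class. The Gowdy class was studied numerically in [Be2, BEF].

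### 1.1. Non-genericity

Let $\Sigma$ be a closed connected three-manifold. Let $\mathcal D(\Sigma)$ be the set of smooth solutions of the constraint equations for (1.1), with the $C^\infty$ topology. It is a Baire space. By a development we always mean the maximal globally hyperbolic one.

**Theorem 1.1 (Main result, rough version).** *The data whose development has an observer asymptotic to the Nariai spacetime, or to a slowly rotating Nariai spacetime, form a meagre subset of $\mathcal D(\Sigma)$.*

The precise statement is Theorem 6.4. The data need not be close to any explicit solution.

### 1.2. Cosmic no-hair near Nariai

For data near (1.2) we distinguish three types of future.

- **(A)** The solution is future complete and has a smooth compact conformal boundary $\mathcal I^+$.
- **(B$_k$)** There are $k\ge1$ expanding regions, each with a smooth piece of $\mathcal I^+$, and $k$ collapsing regions. Every observer who enters none of them sees convergence to a subextremal Kerr–de Sitter metric.
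- **(C)** All future timelike curves have uniformly bounded length.

**Theorem 1.2 (Generic behaviour, rough version).** *For every $L>0$, an open and dense subset of a neighbourhood of the Nariai data consists of data of types (A), (B$_k$) and (C). Type (B$_k$) occurs with arbitrarily large $k$ in every neighbourhood of the Nariai data.*

**Theorem 1.3 (The threshold, rough version).** *Let $L\notin2\pi\mathbb Z$. Every solution near Nariai lies on a curve of solutions $D_s$ with two critical values $s_-\le s_+$. The solution $D_s$ is future complete exactly for $s\ge s_+$, and of type (A) exactly for $s>s_+$. It is of type (C) for $s<s_-$, and of type (B$_k$), for some $k$, for almost every $s\in(s_-,s_+)$. In particular, type (A) is open and dense among the future complete solutions near Nariai.*

The precise versions are Theorems 6.5 and 5.6. The last assertion of Theorem 1.3 is the cosmic no-hair conjecture near its standard counterexample. The threshold $s_+$ is of the kind observed numerically in [Be2, BEF]. Theorem 1.2 realizes in classical vacuum gravity the many-black-hole configurations proposed by Bousso [Bo]. Extremal black holes were proposed as critical solutions in [KU]; see [Ta] for their formation when $\Lambda>0$. The stability theorems [HV, HPV] concern a fixed subextremal Kerr–de Sitter metric and do not apply at Nariai.

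We do not prove the cosmic no-hair conjecture for general data. For $L\in2\pi\mathbb Z$ we show that the complete solutions not of type (A) are nowhere dense among all nearby solutions, but not among the complete ones. We say nothing about the singularities in the collapsing regions.

### 1.3. Method of proof and outline

The main point is a monotonicity statement. Along suitable curves of solutions, the expansion of a distinguished null congruence increases strictly with the parameter, uniformly in time. A Sard-type argument then excludes Nariai limits for almost every parameter (Section 5). Section 6 produces such curves through a dense set of data. It uses high-frequency waves to remove Killing fields, building on [FMM, BCS].

Sections 2–4 supply the a priori estimates. In the frame with $\Psi_1=\Psi_3=0$, the Weyl components $\Psi_0,\Psi_4$ satisfy exact Teukolsky equations; compare [LS]. We prove decay by commuting with an operator whose symbol vanishes on the unstable manifold of the trapped set, an idea from [Dy, Hi, HK, Ma]. The metric is recovered from a quantitative analogue of Wald's theorem [Wa] that $\Psi_0$ and $\Psi_4$ determine a perturbation up to changes of parameters.

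## 2. Analysis

### 2.1. Domains

We use the flat form of the Nariai metric,
$$g_N=-dt^2+e^{2t}dx^2+g_{\mathbb S^2},\tag{2.1}$$
which is invariant under $(t,x)\mapsto(t+t_0,x_0+e^{-t_0}x)$. Put $y=e^tx$. In the coordinates $(t,y)$, the fields $e_0=\partial_t+y\partial_y$ and $e_1=\partial_y$ are orthonormal, and
$$[e_1,e_0]=e_1,\qquad\nabla_{e_1}e_0=e_1,\qquad\nabla_{e_1}e_1=e_0,\qquad\nabla_{e_0}e_i=0.$$

A *box* is a rectangle in $(t,x)$ times $\mathbb S^2$. A *tube of radius $R$* is a set $\{0\le t\le t_1,\ |y|\le R\}\times\mathbb S^2$ with $t_1\le\infty$. Its *axis* is $y=0$. Norms are defined using $e_0$, $e_1$ and the connection $\bar\nabla$ of the sphere. For $R\ge2$ and metrics near $g_N$, no future causal curve enters a tube through its side.

We fix large integers $n_0\ll N$, then a small $\delta$, and then $\epsilon$ small depending on $\delta$. Implicit constants do not depend on $\delta$, $\epsilon$ or the length of a tube.

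### 2.2. Linear waves

On a homogeneous Hermitian bundle over $\mathbb S^2$, consider
$$P_0=e_0^2+e_0-e_1^2+Be_1+A.$$
Here $B$ and $A-\bar\nabla^*\bar\nabla$ are invariant, parallel, self-adjoint endomorphisms, and $|B|\le4$.

**Proposition 2.1.** *Let $\lambda>-\frac12$ satisfy $\lambda^2+\lambda+\inf\operatorname{spec}A>0$. Given $k$ and $R\ge2$, there is $k'$ such that the following holds for small $\delta$. Let $P$ have real scalar principal symbol and coefficients $\delta$-close in $C^{k'}$ to those of $P_0$ on a tube of radius $R+1$. If $|\partial^{\le k'}u|\le1$ at $t=0$ and $|\partial^{\le k'}Pu|\le e^{\lambda t}$, then $|\partial^{\le k}u|\lesssim e^{\lambda t}$ for $|y|\le R$.*

The perturbation $P-P_0$ need not be stationary or decaying.

*Proof.* **Step 1. Reductions.** Normalize the coefficient of $e_0^2$ to be $1$. Cut off $P-P_0$, the source and the data in $R<|y|<R+1$. This does not change $u$ for $|y|\le R$, and we now work on $y\in\mathbb R$.

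Commuting with $e_1$ and the rotation fields gives a system of the same form, with $e_0$ replaced by $e_0+J$ for a constant diagonal matrix $J\ge0$. The matrix $J$ only adds terms of favourable sign below, so we omit it. By Duhamel's formula and Sobolev embedding, it suffices to show the following for some $\lambda'<\lambda$. If $Pu=0$, the energy at time $t$, with weight $\chi=\langle y\rangle^{-1}$, is bounded by $Ce^{2\lambda'(t-t')}$ times the squared $H^4\times H^3$ norm of the data at any earlier time $t'$.

**Step 2. The unstable manifold.** Let $\vartheta,\eta,\xi$ be the symbols of $e_0,e_1,\bar\nabla$. The principal symbol of $-P$ is $(\vartheta-H_+)(\vartheta-H_-)$, where $H_\pm$ is $O(\delta)$-close to $\pm(\eta^2+|\xi|^2)^{1/2}$. Along the Hamilton flow of $\vartheta-H_\pm$ we have $\dot\eta=-\eta+\partial_yH_\pm$.

We look for an invariant graph $\eta=|\xi|f_\pm(t,y,\omega,\xi/|\xi|)$ with $f_\pm=0$ at $t=0$. Invariance is a quasilinear transport equation on $\mathbb R\times S^*\mathbb S^2$,
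$$(e_0+Y+1)f_\pm=O(\delta),\qquad Y=\mp G+O(|f_\pm|+\delta),$$
where $G$ is the geodesic vector field. The field $\partial_y$ and the lifted rotations span the tangent space and commute with $G$. For a product $Z^\alpha$ of them containing $j$ factors $\partial_y$,
$$(e_0+Y+1+j)Z^\alpha f_\pm=O\big(\delta+\|f_\pm\|_{C^{|\alpha|}}^2\big).$$
Integration along characteristics and a continuity argument show that $f_\pm$ exists on the whole time interval and is $O(\delta)$ in any fixed $C^l$. The equation gives the same bound for its $e_0$-derivatives.

Let $w_\pm=\eta-\psi(\eta/|\xi|)|\xi|f_\pm$, where $\psi\in C_c^\infty$ equals $1$ on $[-1,1]$. Let $w$ be affine in $\vartheta$ and equal to $w_\pm$ at $\vartheta=H_\pm$.

**Step 3. Commutation.** Write $\mathrm{Op}^j$ for the time-dependent pseudodifferential operators of order $j$ on $\mathbb R\times\mathbb S^2$ whose symbols, with their $e_0$-derivatives, satisfy uniform estimates. Put $\mathcal O=\mathrm{Op}^1+\mathrm{Op}^0e_0$. Quantizing $iw$ gives
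$$W=e_1+iF_1+F_0e_0,\qquad F_j\in\delta\,\mathrm{Op}^j\ \text{ with real scalar symbols}.$$

Let $P_j$ be $P$ with $e_0$ replaced by $e_0+j$ in the part $P_0$. For $P=P_0$ we have $e_1P_j=P_{j+1}e_1$. Hence $WP_j-P_{j+1}W$ has coefficients $O(\delta)$, order two, and degree two in $e_0$. Its principal symbol is scalar. By the invariance of the graph, its restriction to $\vartheta=H_\pm$ vanishes where $w_\pm=0$, and so is a multiple of $w_\pm$. Interpolating in $\vartheta$ gives
$$WP_j-P_{j+1}W\in\delta\,(\mathcal OW+\mathrm{Op}^0P_j+\mathcal O).$$
Put $u_j=W^ju$. Since $[W,\mathcal O]\subset\mathcal O+\mathrm{Op}^{-1}P_j$, induction yields $P_ju_j\in\delta\sum_{i\le j}\mathcal Ou_i$.

**Step 4. Energy.** Choose $0<\nu<\lambda+\frac12$ with $A-\frac14+\nu^2>0$. Put $\tilde A=A-\frac14+2\nu^2\ge\nu^2$ and $D_j=e_0+\frac12+j$. Define
$$\mathfrak e_j=\tfrac12\int_{\mathbb S^2}|D_ju_j|^2+|e_1u_j|^2+\langle\tilde Au_j,u_j\rangle.$$
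When $P=P_0$,
$$(e_0+1+2j)\mathfrak e_j=\int_{\mathbb S^2}e_1\operatorname{Re}\langle e_1u_j,D_ju_j\rangle-|e_1u_j|^2+\operatorname{Re}\langle(P_j-Be_1+2\nu^2)u_j,D_ju_j\rangle.$$
Let $E_j=\int\chi\mathfrak e_j\,dy$, with the usual $O(\delta)$ correction for the principal part of $P-P_0$. Using $y\chi'=-\chi+\langle y\rangle^{-3}$ and $|\chi'|\le\chi$, we get
$$E_j'\le(2\nu-1-2j)E_j+\int\langle y\rangle^{-3}\mathfrak e_j+5\int\chi|e_1u_j||D_ju_j|+C\delta\sum_{i\le j}E_i.$$
For $j=3$, the first three terms are at most $(2\nu-1+C\delta)E_3$. For $j<3$, the third term is $\lesssim(E_jE_{j+1})^{1/2}+\delta E_j$, because $e_1u_j=u_{j+1}+\delta\,\mathcal Ou_j$. For $j=1,2$, the second term is absorbed by $-2jE_j$.

It remains to treat the second term for $j=0$. Fix $\beta>0$. Since $\int\chi=\infty$, there is $b\in C_c^\infty(\mathbb R)$ with $\langle y\rangle^{-3}-b'\le\beta\chi$. Let $v$ be any of $u$, $D_0u$, $e_1u$, or a rotational covariant derivative of $u$. Then
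$$\int b'|v|^2=-2\operatorname{Re}\langle bv,Wv\rangle+2\operatorname{Re}\langle bv,(iF_1+F_0e_0)v\rangle.$$
The first term on the right is $\lesssim(E_0E_1)^{1/2}+\delta E_0$. As $F_0$ and $F_1$ have real symbols, the second is $\frac{d}{dt}\operatorname{Re}\langle bv,F_0v\rangle+O(\delta E_0)$. Here $\mathrm{Op}^{-1}e_0v$ is estimated using the equation.

Absorb this time derivative into $E_0$. Then $E=\sum_{j\le3}K^{2j}E_j$ satisfies
$$E'\le(2\nu-1+\beta+C_\beta/K+C_{\beta,K}\delta)E.$$
Choose $\beta$, $1/K$ and $\delta$ small, in this order. ∎

### 2.3. Higher derivatives of curvature

**Lemma 2.2.** *Fix $k$ and $\beta>0$. Let $g$ solve (1.1) on a tube of radius $R\ge2$ and be sufficiently close to $g_N$ in $C^{12}$. If $\nabla^j\mathrm{Riem}$ is bounded at $t=0$ for $j\le k+2$, then $|\nabla^j\mathrm{Riem}|\lesssim e^{\beta t}$ for $j\le k$.*

*Proof.* Let $\delta$ be the $C^{12}$ distance. We show by induction on $n\ge8$ that the $L^2$ norm of $\nabla^{n+1}\mathrm{Riem}$ on slices is $\lesssim e^{\beta t}$, for any $\beta$ once $\delta$ is small. Call a term negligible if its $L^2$ norm is $\lesssim e^{\beta t/2}$. Put $\mathsf T=\nabla^n\mathrm{Riem}$. By the inductive hypothesis with a smaller $\beta$ and Sobolev embedding, $\mathsf T$ and $\Box\mathsf T$ are negligible. So are the commutators of derivative indices in $\nabla\mathsf T$.

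Let $u_j$ be $\mathsf T$ with $e_1$ in $j$ derivative slots and spherical vectors in the others. The first derivatives of the $u_j$ control $\nabla\mathsf T$, since the wave equation removes pairs of $e_0$-indices.

Put $D=e_0+\frac12$. Because $\nabla_{e_1}e_1=e_0$, each $e_1$-slot contributes $2Du_j$ to the equation for $u_j$. The four curvature slots contribute at most $8|e_1u_j|$. The energies $E_j=\frac12\int|Du_j|^2+|e_1u_j|^2+|\bar\nabla u_j|^2+|u_j|^2$, corrected by $O(\delta)$ as before, have lateral flux of favourable sign. Therefore
$$E_j'\le\int\big(-|e_1u_j|^2-2j|Du_j|^2+8|e_1u_j||Du_j|\big)+C\delta\sum_iE_i+Ce^{\beta t/2}\Big(\sum_iE_i\Big)^{1/2}.$$
For $j=n$ the integrand is nonpositive. For $j<n$, $|e_1u_j|\le|\bar\nabla u_{j+1}|$ up to negligible terms. So $E=\sum K^{2j}E_j$ obeys $E'\le(C/K+C_K\delta)E+C_Ke^{\beta t/2}E^{1/2}$, which closes the induction. ∎

## 3. Curvature equations and the Kerr–de Sitter family

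### 3.1. The adapted frame

Let $g$ solve (1.1) and be close to $g_N$. Its self-dual Weyl tensor has a simple eigenvalue. This determines, up to boosts and rotations, a null tetrad $(l,n,m,\bar m)$ with $\Psi_1=\Psi_3=0$, with $l,n$ close to $(e_0\pm e_1)/\sqrt2$ and $\Psi_2$ close to $-\frac13$. Put
$$\mathcal H=\operatorname{span}(l,n),\qquad\mathcal V=\mathcal H^\perp,\qquad\zeta=(-3\Psi_2)^{-1/3},\qquad\Psi=(\Psi_0,\Psi_4).$$

We use the GHP equations of [PR, §4.12], applied to $-g$. The symbol $O(\Psi)$ denotes an expression linear in $\Psi,\bar\Psi$ and their derivatives, with bounded coefficients. Together with their primed versions, the Bianchi identities read
$$3\Psi_2\kappa=(\eth'-\tau')\Psi_0,\quad3\Psi_2\sigma=(\text{þ}'-\rho')\Psi_0,\quad\text{þ}\Psi_2=3\rho\Psi_2+\sigma'\Psi_0,\quad\eth\Psi_2=3\tau\Psi_2+\kappa'\Psi_0.\tag{3.1}$$
The Ricci identities include
$$\text{þ}\rho=\rho^2+S,\qquad S=\eth'\kappa+\sigma\bar\sigma-\bar\kappa\tau-\tau'\kappa=O(\Psi),\tag{3.2}$$
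$$\text{þ}\tau=(\tau-\bar\tau')\rho+O(\Psi),\quad\eth\tau=\tau^2+O(\Psi),\quad\text{þ}'\rho-\eth'\tau=\rho\bar\rho'-\tau\bar\tau-\Psi_2-\tfrac13+O(\Psi).\tag{3.3}$$
Inserting (3.1) into $\text{þ}\sigma-\eth\kappa=(\rho+\bar\rho)\sigma-(\tau+\bar\tau')\kappa+\Psi_0$ gives the exact equation
$$\Big[\big(\text{þ}-4\rho-\bar\rho-\tfrac{\sigma'\Psi_0}{\Psi_2}\big)(\text{þ}'-\rho')-\big(\eth-4\tau-\bar\tau'-\tfrac{\kappa'\Psi_0}{\Psi_2}\big)(\eth'-\tau')-3\Psi_2\Big]\Psi_0=0.\tag{3.4}$$
On $g_N$, twice this operator is
$$(e_0+e_1-1)(e_0-e_1+2)-2\eth\eth'+2=e_0^2+e_0-e_1^2+4e_1-2\eth\eth'.$$
On spin weight two, $-2\eth\eth'$ has eigenvalues $(\ell-1)(\ell+2)\ge4$. Thus Proposition 2.1 applies to $\Psi_0$, and likewise to $\Psi_4$, with every $\lambda>-\frac12$.

### 3.2. Model metrics

We need the Kerr–de Sitter family in a form that is regular at Nariai. For $(\mathsf m,a)$ near $(\frac13,0)$, put
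$$\Delta=(r^2+a^2)(1-\tfrac{r^2}3)-2\mathsf mr,\qquad d\hat r=\frac{dr}{r^2+a^2},\qquad\mathcal F(\hat r)=\frac{\Delta}{(r^2+a^2)^2}.$$

Prescribe $r$ near $1$ and a small $d\hat r$ at a point, subject to $|d\hat r|^2=\mathcal F$. There is then a Lorentzian surface $g_2=-dT^2+b^2dx^2$ on which $\nabla^2\hat r=\frac12\mathcal F'g_2$. To construct it, solve $\hat r_{xx}=\mathcal F'/2$ along $T=0$, with $\hat r_T$ constant. Then solve $\hat r_{TT}=-\mathcal F'/2$ and $b_{TT}=-\mathcal F''b/2$, with $b=1$ and $b_T=0$ initially. If $d\hat r\ne0$, this is the metric $-\mathcal Fdv^2+2\,dv\,d\hat r$ in Fermi coordinates. The Hessian equation therefore holds in general, by analyticity.

Let $K$ be the Killing field with $\iota_K\mathrm{vol}=-d\hat r$. Put $\Xi=1+a^2/3$, $p=a\cos\theta$, $\varrho^2=r^2+p^2$ and $\Delta_\theta=1+p^2/3$. Lift $g_2^{-1}$ and $K$ horizontally, using a connection for rotations in $\phi$ with curvature $2a\Xi r(r^2+a^2)^{-1}\mathrm{vol}$. Define
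$$\varrho^2g^{-1}=g_2^{-1}+\Delta_\theta\partial_\theta^2+\frac1{\Delta_\theta\sin^2\theta}\Big(a\sin^2\theta\,K+\frac{\Xi\varrho^2}{r^2+a^2}\partial_\phi\Big)^2.$$
Where $\Delta\neq0$ this is the Boyer–Lindquist form of Kerr–de Sitter. If $r$ is constantly a double root of $\Delta$, it is the rotating Nariai metric.

We call these metrics, with any rotation axis, *models*. On any fixed box they depend smoothly on the parameters and tend to $g_N$. With a suitable orientation they satisfy
$$\Psi=0,\quad(3\mathsf m)^{1/3}\zeta=r-ip,\quad dr|_{\mathcal V}=0,\quad dp|_{\mathcal H}=0,\quad\varrho^2\Box r=\Delta',$$
$$\varrho^2|\nabla^{\mathcal H}r|^2=\Delta,\qquad\varrho^2|\nabla^{\mathcal V}p|^2=(a^2-p^2)(1+p^2/3).\tag{3.5}$$

On any solution near $g_N$, we use (3.5) pointwise to define scalar functions $\mathsf m$ and $a^2\geq0$. We substitute $(3\mathsf m)^{1/3}\zeta$ for $r-ip$ and $(3\mathsf m)^{1/3}d\zeta$ for its differential. The implicit function theorem applies, because at Nariai the Jacobian in $((3\mathsf m)^{1/3},a^2)$ is triangular with diagonal $(-2,1)$.

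Let $r_*$ be the critical point of $\Delta$ near $1$. Put $\mu=\Delta(r_*)$ and $\varphi=r-r_*$. A model is subextremal exactly when $\mu>0$. Let $\varphi_0,\varphi_1$ be the components of $(3\mathsf m)^{1/3}d\operatorname{Re}\zeta$ in the orthonormal frame of $\mathcal H$ obtained from $e_0,e_1$. Set
$$z=(z_+,z_1,z_-)=(\varphi_0+\varphi,\ \varphi_1,\ \varphi_0-\varphi).$$

Consider a model that is $O(\delta)$-close to $g_N$. By (3.1) and (3.2), $\nabla^2r(l,l)=\nabla^2r(n,n)=0$. Since $dr|_{\mathcal V}=0$, the components of $\nabla^2r$ with an index in $\mathcal V$ are $O(\delta|z|)$. The formula for $\Box r$ then gives $\nabla^2r=-\varphi g|_{\mathcal H}+O(\delta|z|)$. Hence, up to errors $O(\delta|z|)$,
$$e_0z_\pm=\pm z_\pm,\quad e_0z_1=0,\quad e_1z_+=2z_1,\quad e_1z_1=z_-,\quad e_1z_-=0,\quad\bar\nabla z=0.\tag{3.6}$$
Moreover, by (3.5),
$$z_1^2-z_+z_-=(1+O(\delta))\mu+O(\delta|z|^2).\tag{3.7}$$

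### 3.3. Rigidity

Let $U_1=\{|t|\le1,|x|\le15\}\times\mathbb S^2$ and $U_0=\{|t|\le\frac12,|x|\le14\}\times\mathbb S^2$. Let $o$ be a point with $t=x=0$.

**Proposition 3.1.** *Let $g$ solve (1.1) on $U_1$ and be $O(\delta)$-close to $g_N$ in $C^{n_0}$. There are a model $g'$ with the same $\mathsf m,a^2,z$ at $o$, and an embedding $\Phi:U_0\to U_1$ that is $O(\delta)$-close to the identity in $C^1$, such that for all $k$*
$$\|\Phi^*g-g'\|_{C^0}\lesssim\|\Psi\|_{C^3(U_1)},\qquad\|\Phi^*g\|_{C^k}\le C_k\Big(1+\max_{j\le k+2}\sup|\nabla^j\mathrm{Riem}|\Big)^{C_k}.$$

*Proof.* **Step 1. A closed system.** Let $\pi$ be the projection onto $\mathcal H$, and put $\mathfrak j=(\pi,\zeta,\nabla\zeta,\nabla^2\zeta)$. Modulo $O(\Psi)$, the curvature is a function of $(\pi,\zeta)$. By (3.1), $\nabla\pi$ is a function of $(\pi,\zeta,\nabla\zeta)$ modulo $O(\Psi)$.

By (3.2) and (3.3), the following hold modulo $O(\Psi)$ and terms quadratic in $(\zeta-1,\nabla\zeta)$ and their conjugates:
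$$\nabla^2\zeta=0\ \text{ on }\operatorname{span}(l,m)\text{ and on }\operatorname{span}(n,\bar m),\qquad\Box\zeta=-2(\zeta-1).\tag{3.8}$$
Among any three tetrad vectors, two lie in the same one of these planes. Differentiating the first relation and commuting derivatives therefore determines $\nabla^3\zeta$. Thus $\nabla\mathfrak j=\mathcal A(\mathfrak j)+O(\Psi)$ for a smooth Lorentz-equivariant map $\mathcal A$.

**Step 2. Rolling.** By §3.2 we can choose a model $g'$ and a linear isometry $L_0$ at $o$, close to the identity, which match the adapted frames and the values of $\zeta$, $\nabla^{\mathcal H}\operatorname{Re}\zeta$ and $\nabla^{\mathcal V}\operatorname{Im}\zeta$. Put
$$d=|\mathfrak j-L_0^*\mathfrak j'|(o)+\|\Psi\|_{C^3}.$$
Roll $g$ on $g'$ along a path $c$ from $o$ of bounded length. This gives a path $c'$, which is $O(\delta)$-close to $c$, and parallel isometries $L$ with $\dot c'=L\dot c$.

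By Step 1 and Grönwall's lemma, $\mathfrak j-L^*\mathfrak j'=O(d)$. Hence $\mathrm{Riem}-L^*\mathrm{Riem}'=O(d)$. This difference is the curvature of the rolling connection, and $U_1$ is simply connected. So the final value of $(c',L)$ depends only on the endpoint of $c$, up to $O(d)$.

Cover a neighbourhood of $U_0$ by finitely many small normal balls, and roll to their centres. The maps $\psi_i=\exp'\circ L_i\circ\exp^{-1}$ satisfy $\psi_i^*g'-g=O(d)$, and they agree on overlaps up to $O(d)$ in $C^1$. Average them in $\mathbb R^2\times\mathbb R^3$, using a partition of unity built from smooth functions of the $\psi_i$, and project to $\mathbb R^2\times\mathbb S^2$. Let $\Phi$ be the inverse of the resulting map. Then $\Phi^*g-g'=O(d)$. The $C^k$ bound holds because $\Phi$ is built from normal coordinates of $g$.

**Step 3. We claim that $d\lesssim\|\Psi\|_{C^3}$.** Otherwise there is a sequence with $\delta\to0$ and $\|\Psi\|_{C^3}/d\to0$. Along a subsequence, $(\Phi^*g-g')/d$ converges weakly to a bounded solution $h$ of the linearized equations on Nariai. The functions $(\zeta\circ\Phi-\zeta')/d$ converge to the linearization $u$ of $\zeta$ at $h$.

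The normalized differences of $(\zeta,\nabla\zeta,\nabla^2\zeta)$ along paths are equi-Lipschitz by Step 1. A change of path alters them by $O(\delta)$. So they converge to the $2$-jet of $u$. This jet is nonzero at $o$, and $u$ satisfies the linearization of (3.8).

The equations $\nabla^2u(m,m)=\nabla^2u(\bar m,\bar m)=0$ give $u=u_0+\sum c_iY_i$, where the $Y_i$ are the first spherical harmonics. The mixed equations make the $c_i$ constant. The remaining ones say that $\nabla^2u_0=-u_0\,g_N|_{\mathcal H}$.

The $SO(3)$-average of $h$ is $O(3)$-invariant, while $\operatorname{Im}\Psi_2$ is odd under reflections. Hence $u_0$ is real. By the Gauss equation, the Gauss curvature of the spheres has variation $-2\operatorname{Re}u$. Such a variation is orthogonal to the $Y_i$, as one sees by integrating by parts with $\bar\nabla^2Y_i=-Y_ig_{\mathbb S^2}$. Hence the $c_i$ are imaginary.

By the choice of $g'$, the quantities $u$, $\nabla^{\mathcal H}\operatorname{Re}u$ and $\nabla^{\mathcal V}\operatorname{Im}u$ vanish at $o$. This forces $u=0$, a contradiction. ∎

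## 4. Evolution of a neck

A *neck* in a development is an acausal spacelike embedding of $[-100,100]\times\mathbb S^2$ whose data are $\epsilon$-close in $C^N$ to those of $\{t=0\}$ in (2.1). An *observer* is a future inextendible causal curve starting on the neck at $|x|\le20$. It *exits* at the first point where $|\operatorname{Re}\zeta-1|=\delta$. The *sign* of the exit is that of $\operatorname{Re}\zeta-1$.

Let $\epsilon_\Psi\lesssim\epsilon$ be the $C^{n_0}$ norm of $\Psi$ on the neck. Put $\mathcal E(t)=C_1\epsilon^{1/2}e^{-t/6}$, with a constant $C_1$ fixed below.

### 4.1. A priori estimates

**Proposition 4.1.** *For every observer there is an embedded tube of radius $60$, starting on the neck, on which $g$ is $O(\delta)$-close to $g_N$ in $C^{n_0}$. It contains the observer in $\{|y|\le2\}$ up to its exit, and continues for five more units of time. If there is no exit, the tube is infinite. For $|y|\le55$ the following hold.*

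1. *$|\partial^{\le k}\Psi|\lesssim\epsilon_\Psi e^{-2t/5}$, for any $k$ fixed before $n_0$.*
2. *On each unit time interval, $g$ is $O(\mathcal E)$-close in $C^{n_0}$ to a metric isometric to part of a model. In particular $|d\mathsf m|+|da^2|\lesssim\mathcal E$, and (3.6) holds with additional errors $O(\mathcal E)$.*
3. *$z_-=O(\delta^2)$, $z_1=O(\delta^{3/2})$ and $\operatorname{Re}\zeta-1=\varphi+O(\epsilon^{1/2})$.*

*Proof.* Put $t_k=10k$. We construct charts $\Phi_k$ on the boxes
$$B_k=\{t_k\le t\le t_k+20,\ |x-x_k|\le10e^{-t_k}\}\times\mathbb S^2,$$
where $x_k$ is the position of the observer at time $t_k$ in the preceding chart. We require two properties.

- The metric $\Phi_k^*g$ is $\mathcal E(t_k)$-close in $C^{n_0}$ to a model with $a\le\delta$ and with $|z|\le3\delta$ at the base point. It is then $O(\delta)$-close to $g_N$.
- The map $\Phi_{k-1}^{-1}\Phi_k$ is $O(\delta)$-close to the identity in $C^{n_0+1}$ for $t\le t_k+6$.

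Cauchy stability gives $\Phi_0$, with model $g_N$, on the wider box $|x-x_0|\le70$.

Suppose that $\Phi_0,\dots,\Phi_k$ exist. Interpolate between $\Phi_{j-1}$ and $\Phi_j$ on $t_j+5\le t\le t_j+6$. Let $x_{k+1}$ be the position of the observer at time $t_{k+1}$, or at its exit if that comes first. Since $|x_{j+1}-x_j|\le2e^{-t_j}$, the glued chart contains the tube of radius $60$ and length $t_k+20$ around $x=x_{k+1}$.

Past causal curves stay in this tube until they meet the neck, which is embedded and acausal. Hence the tube is embedded and causally convex.

Proposition 2.1 and (3.4) give (1). The inductive hypothesis gives (2). Integrating, we find that $\mathsf m-\frac13$, $a^2$ and $\mu$ are $O(\epsilon^{1/2})$. We know that $|z|\lesssim\delta$. The equations for $z_-$ in (3.6) then give $z_-=O(\delta^2)$, and (3.7) gives $z_1=O(\delta^{3/2})$. This proves (3). On the observer $|\varphi|\le\delta+O(\epsilon^{1/2})$ before the exit, so $|z|\le3\delta$ there.

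If the observer has not exited by $t_{k+1}$, apply Proposition 3.1 at its position. By (1), the $C^0$ error is $\lesssim\epsilon e^{-2t_{k+1}/5}$. By Lemma 2.2, the $C^{2n_0+20}$ norm is $\lesssim e^{t_{k+1}/20}$. Interpolation bounds the $C^{n_0+10}$ error by $C\epsilon^{1/2}e^{-t_{k+1}/6}$.

Now solve (1.1) from the central slice of $U_0$, in wave map gauge relative to the new model. That slice is acausal, so the solution lies in the development. Cauchy stability gives $\Phi_{k+1}$. The constant in its error does not involve $C_1$, and we use it to fix $C_1$. The transition map is an isometry between two metrics $O(\delta)$-close to $g_N$, and its $1$-jet is $O(\delta)$-close to the identity at one point. This gives the second property.

If the construction never stops, take the axis $x=\lim x_k$. The resulting tube contains the whole observer, since otherwise an infinitely long timelike curve would lie between the neck and a point. ∎

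By (2) and (3), wherever $|\operatorname{Re}\zeta-1|\ge\delta/2$ in the tube, $d\operatorname{Re}\zeta$ is timelike and $|\operatorname{Re}\zeta-1|$ increases to the future. In particular, exits are transversal.

**Proposition 4.2.** *In an infinite tube, $\mathsf m$, $a^2$ and $\mu$ converge exponentially, the limit $\mu_\infty$ is nonnegative, and*
$$|z|\lesssim\mu_\infty^{1/2}+\epsilon^{1/4}e^{-t/12}\lesssim\epsilon^{1/4}.\tag{4.1}$$
*If $\mu_\infty>0$, then at late times $z_1^2=(1+O(\delta))\mu_\infty$ and $|z_\pm|\lesssim\delta|z_1|$ on the axis. Causal geodesics that do not exit are future complete.*

We call a non-exiting observer *subextremal* if $\mu_\infty>0$, and *extremal* if $\mu_\infty=0$. In the extremal case $z\to0$, so the geometry converges to a rotating Nariai metric, which is $g_N$ if $a\to0$.

*Proof.* Convergence follows from Proposition 4.1(2). On the axis, integrate the equation for $z_-$ forwards. Integrate the equation for the bounded function $z_+$ backwards from infinity. This gives
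$$|z_\pm(t)|\lesssim\mathcal E(t)+\delta\sup_{t'}e^{-|t-t'|/2}|z(t')|.$$
Estimating $z_1$ by (3.7), we get
$$|z(t)|\lesssim|\mu_\infty|^{1/2}+\mathcal E(t)^{1/2}+\delta^{1/2}\sup_{t'}e^{-|t-t'|/2}|z(t')|.$$
The last term can be absorbed, and (3.6) extends the bound across the tube. If $\mu_\infty\ne0$, it follows that $|z_\pm|\lesssim\delta|\mu_\infty|^{1/2}$ on the axis at late times. Then (3.7) gives $\mu_\infty>0$ and the formula for $z_1$.

Let $P$ be the tangent of an affinely parametrized causal geodesic. Carter's quantity $|\zeta|^2|P^{\mathcal V}|^2-(\operatorname{Im}\zeta)^2g(P,P)$ is conserved in every model. So its $t$-derivative is $O(\mathcal E|P|^2)$. Also $dP^1/dt=-P^1+O(\delta|P|)$. Together these bound $|P|$, so the affine parameter is unbounded. ∎

### 4.2. Data near Nariai

Let $\Sigma=(\mathbb R/L\mathbb Z)\times\mathbb S^2$, and let $\mathcal U$ be a small neighbourhood of the data of (1.2) at $T=0$. By Cauchy stability, every causal curve from $\Sigma$ passes through the centre of a neck after a time bounded in terms of $L$. So the preceding results apply to all of these curves. In this setting constants may depend on $L$, and $\epsilon_\Psi$ includes the initial time slab.

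Let $\mathcal N$ be the set of points reached by causal curves from $\Sigma$ before they exit.

**Proposition 4.3.** *The future boundary of $\mathcal N$ is a smooth spacelike hypersurface $\mathcal S_+\cup\mathcal S_-$, with $\operatorname{Re}\zeta=1\pm\delta$ on $\mathcal S_\pm$. The rest of $J^+(\Sigma)$ is the disjoint union of the future domains of dependence of its components. In $D^+(\mathcal S_+)$, causal geodesics are future complete and all causal curves end on a smooth spacelike conformal boundary. In $D^+(\mathcal S_-)$, timelike curves have uniformly bounded length.*

*Proof.* The past of a point of $\mathcal N$ lies in its tube, apart from the initial slab. The monotonicity of $|\operatorname{Re}\zeta-1|$ shows that $\mathcal N$ is an open past set in $J^+(\Sigma)$, with the stated boundary. Every past inextendible causal curve from a later point crosses that boundary. This gives the decomposition.

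Fix $\delta$ and let $\epsilon\to0$. By Proposition 4.1, the data on $\mathcal S_\pm$ near any point converge, on $[-10,10]\times\mathbb S^2$, to those of $r=1\pm\delta$ in the extremal Schwarzschild–de Sitter metric
$$-\frac{dr^2}{f}+f\,dx^2+r^2g_{\mathbb S^2},\qquad f=\frac{(r-1)^2(r+2)}{3r}.$$
Measured on the initial slice, light rays travel a total distance $f(1\pm\delta)^{1/2}|\int dr/f|<2$ in the $x$-direction. So the causal future of the central part lies well inside the domain of dependence.

On the plus side this metric has a smooth conformal boundary at $r=\infty$. Friedrich's conformal field equations reduce to a symmetric hyperbolic system that is regular there. Hence sufficiently close data, in a fixed finite Sobolev norm, also have a smooth conformal boundary in that domain of dependence [Fr1, Fr2]. These local completions agree on overlaps by uniqueness.

On the minus side, the expansion of the normal geodesics tends to $-\infty$ in finite time. By Cauchy stability, in the perturbed solution it is below $-9$ after a fixed time. The Raychaudhuri equation then produces a focal point within one more unit of time. Every point of $D^+(\mathcal S_-)$ is joined to $\mathcal S_-$ by a maximizing geodesic, which gives the length bound. ∎

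Types (A) and (C) now have a precise meaning: $\mathcal N$ is relatively compact, with future boundary $\mathcal S_+$ and $\mathcal S_-$ respectively. Type (B$_k$) means that $\mathcal S_+$ and $\mathcal S_-$ each have $k$ components and all non-exiting observers are subextremal.

## 5. Monotonicity and the threshold

In this section the starting surface is either a neck or the surface $\Sigma$ of §4.2.

### 5.1. Generators

A *generator* $\gamma_q$ is the integral curve of $l$ from a point $q$ of the starting surface. Normalize $l$ at $q$ against the unit normal, and along the curve by $g(\nabla_ll,n)=0$. Let $v$ be the corresponding parameter, with $v=0$ at $q$. Let $V(q)\le\infty$ be its value at the exit. By Cauchy stability and transversality, $V$ is continuous in $q$ and in the data. Where $V<\infty$, the sign of the exit is locally constant.

In a tube write $l=\mathsf b^{-1}\hat l$ with $dt(\hat l)=1$. Then
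$$\dot y=y+1+O(\delta),\qquad\dot\omega=O(\delta),\qquad\tfrac{d}{dt}\log\mathsf b=1+O(\delta),\qquad\tfrac{dv}{dt}=\mathsf b,\tag{5.1}$$
with errors small in $C^1$. So $\mathsf b$ is comparable to $1+v$, and $\log(1+v)=(1+O(\delta))t+O(1)$.

Put $\Theta=-\operatorname{Re}\rho$. By (3.1) and Proposition 4.1,
$$-\mathsf b\rho=(1+O(\delta))(\varphi_0+\varphi_1)+O(\delta|z|+\mathcal E).\tag{5.2}$$
Thus $(1+v)|\rho|\lesssim\delta$. At an exit, $(1+v)|\Theta|\gtrsim\delta$ and $\Theta$ has the sign of the exit.

**Lemma 5.1.** *We have $\int_0^V|\rho|\,dv\lesssim\delta$. If $V=\infty$, then $|\rho|\lesssim\epsilon_\Psi(1+v)^{-4/3}$. If at some point $|\Theta|\ge|\rho|/2$ and $|\rho|\ge C\epsilon_\Psi(1+v)^{-4/3}$, with $C$ large, then the generator exits with the sign of $\Theta$.*

*Proof.* Equation (3.2) reads $d\rho/dv=\rho^2+S$. Since $S$ has boost weight two, $|S|\lesssim\epsilon_\Psi(1+v)^{-7/3}$. Integrating backwards from $v_1$ gives
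$$|\rho(v)|\le\Big(\frac{1+v_1}{1+v}\Big)^{C\delta}|\rho(v_1)|+C\epsilon_\Psi(1+v)^{-4/3}.$$
This proves the first two claims. For $v\ge v_0$ it follows that $\rho(v)=(1+O(\delta))\rho(v_0)+O(\epsilon_\Psi(1+v_0)^{-4/3})$, which proves the third. ∎

By (5.1), generators that leave the strip $-2\le y\le0$ do not return to it. A shooting argument shows that on each initial segment $\{\omega=\text{const}\}$, some generator stays in the strip of a given infinite tube. By (4.1) it does not exit. Thus **every extremal observer yields an extremal generator from the segment $\omega=\omega_0$**. On a neck, it starts within distance $3$ in $x$ of the observer.

Along extremal generators, $|\mu|\lesssim(1+v)^{-1/7}$ uniformly. So the pairs (data, $q$) with $\gamma_q$ extremal form a closed set.

**Proposition 5.2.** *A subextremal generator has generators of both exit signs nearby. Data in $\mathcal U$ with no extremal observer are of type (A), (B$_k$) or (C), and they form an open set.*

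*Proof.* Work in the tube of a subextremal generator $\gamma_q$. For two generators from the same segment $\{\omega=\text{const}\}$, (5.1) preserves the cone $|\Delta\omega|\le|\Delta y|$, and $\Delta y$ grows exponentially. So exactly one generator from each segment stays in the strip, and it depends continuously on $\omega$.

The other generators near $q$ leave the strip at a late time, through $y=0$ or $y=-2$ according to the side on which they start. There, by (3.6), (5.2) and Proposition 4.2,
$$-\mathsf b\rho=(y+1)z_1+O(\delta|z_1|).$$
By Lemma 5.1 they exit, with opposite signs on the two sides.

Suppose there is no extremal observer. Then the compact set $\{V=\infty\}\subset\Sigma$ is locally a graph over $\mathbb S^2$. It is therefore a finite union of disjoint spheres, and the exit sign alternates across them. Every point of $\mathcal N$ and of its boundary lies on a generator, so $\mathcal S_\pm$ is homeomorphic to the set of $q$ with exit sign $\pm$. With $2k>0$ spheres we get type (B$_k$). With none we get (A) or (C).

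Openness follows from the closedness noted above and the compactness of $\Sigma$. ∎

### 5.2. Transversal families

We use two spherically symmetric families through Nariai.

- For a neck, take the extremal Schwarzschild–de Sitter data at $r=1+s$, with the $x$-direction normalized to unit length. They depend smoothly on $s$ through $s=0$.
- For $\Sigma$, take $D_s^0=(\gamma_s,s\gamma_s)$ with $\gamma_s=(1-3s^2)^{-1}(dx^2+g_{\mathbb S^2})$.

In both families $\Psi=0$, and initially $-\rho=s/\sqrt2+O(s^2)$. We call the derivative at $s=0$ the *homogeneous mode*.

A smooth family $D_s$ of data is *transversal* if each $D_s$ satisfies the hypotheses of Section 4 and $\partial_sD_s$ is $O(\epsilon)$-close to the homogeneous mode in $C^{N/2}$. On a neck we require this only for $|x|\le95$.

**Lemma 5.3 (Monotonicity).** *For a transversal family, $\partial_s\Theta(s,q,v)\ge\frac12$ for all $v\le V(s,q)$.*

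*Proof.* Fix $s$, and use dots for $s$-derivatives. We may subtract from $\dot g$ a term $\mathcal L_Xg$, with $X$ vanishing to first order on the starting surface, without changing $\dot\rho$ at fixed $(q,v)$. Solving a wave equation for $X$, we arrange that $h=\dot g-\mathcal L_Xg$ is in linearized wave gauge. Then
$$\nabla^*\nabla h-2\mathring Rh=0,\qquad(\mathring Rh)_{ab}=R_{acbd}h^{cd}.$$

On $g_N$, a component of boost weight $b$ satisfies an equation $P_0h=0$ with $|B|=2|b|$ and $A=\bar\nabla^*\bar\nabla-b^2-2\mathring R$. The endomorphism $\mathring R$ equals $1$ on the traces of the two factors, $-1$ on their trace-free parts, and $0$ on mixed components. In all cases $A\ge-2$. Proposition 2.1 gives, in the tube of $\gamma_q$,
$$|\partial^{\le k}h|\lesssim e^{11t/10}.$$

Next, differentiate (3.4). The variation $\dot\Psi$ solves the same equation with a source bilinear in derivatives of $h$ and of $\Psi$. This source is $O(\epsilon e^{7t/10})$. The initial data of $\dot\Psi$ are $O(\epsilon)$, since $\dot\Psi=0$ for the homogeneous mode. Proposition 2.1 gives $|\partial^{\le2}\dot\Psi|\lesssim\epsilon e^{7t/10}$.

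The linearization of (5.1) grows at rate at most $1+C\delta$ and is forced by derivatives of $h$. At fixed $t$, the variations of the position, of $\log\mathsf b$ and of $\log(1+v)$ are therefore $O(e^{11t/10})$. The same then holds at fixed $v$. Since $\mathsf b^2S=O(\Psi)$, we obtain
$$|\dot S|\lesssim\epsilon\,\mathsf b^{-2}e^{7t/10}\lesssim\epsilon(1+v)^{-5/4}.$$

Finally, $d\dot\rho/dv=2\rho\dot\rho+\dot S$, with $\int|\rho|\,dv\lesssim\delta$. Hence $\dot\rho=-1/\sqrt2+O(\delta)$. ∎

**Lemma 5.4.** *Let $s_1<s_2$, and suppose that the generators from $q$ in $D_{s_1}$ and $D_{s_2}$ both satisfy $(1+v)|\rho|\le\delta^2$ on $[0,v_1]$. Then*
$$s_2-s_1\le2\big(|\rho(s_1,q,v_1)|+|\rho(s_2,q,v_1)|\big).$$

*Proof.* Up to the first $v$ at which some intermediate generator exits, $\Theta$ is monotone in $s$. So $(1+v)|\Theta|\le\delta^2$ for all intermediate $s$. An exit requires $(1+v)|\Theta|\gtrsim\delta$, so none occurs before $v_1$. Now integrate Lemma 5.3 in $s$. ∎

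**Proposition 5.5.** *In a transversal family, for each $q$ at most one $s$ has $V(s,q)=\infty$. The set of $s$ for which $D_s$ has an extremal observer has Hausdorff dimension at most $20/21$. On a neck, this refers to observers starting at $|x|\le10$.*

*Proof.* The first claim follows from Lemmas 5.1 and 5.4 as $v_1\to\infty$.

For the second, let $(s,q)$ and $(s',q')$ give extremal generators, with $q,q'$ close together on the segment $\omega=\omega_0$. By (5.1), the generator from $q'$ in $D_s$ stays in the tube of $\gamma_q$ up to a parameter $v_1\gtrsim|q-q'|^{-1+C\delta}$. There, (4.1) with $\mu_\infty=0$ and (5.2) give
$$|\rho|\lesssim\epsilon^{1/4}(1+v)^{-13/12+C\delta}.$$
The generator from $q'$ in $D_{s'}$ satisfies the same bound by Lemma 5.1. Lemma 5.4 now yields
$$|s-s'|\lesssim|q-q'|^{21/20}.$$
Since $q$ ranges over a one-dimensional set, the claim follows. ∎

### 5.3. The threshold

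**Theorem 5.6.** *Let $L\notin2\pi\mathbb Z$. There are $s_0>0$ and a neighbourhood $\mathcal U$ of the Nariai data with the following property. The development of each $D\in\mathcal U$ is that of $D_0$ for a family $D_s$, $|s|\le s_0$, which has critical values $-s_0<s_-\le s_+<s_0$ depending continuously on $D$.*

1. *For $s>s_+$, $D_s$ is of type (A).*
2. *$D_{s_+}$ is future causally geodesically complete and has an extremal observer.*
3. *For $s<s_+$, $D_s$ is future timelike incomplete. For $s<s_-$ it is of type (C).*
4. *For $s\in(s_-,s_+)$ outside a compact set of Hausdorff dimension less than one, $D_s$ is of type (B$_k$) for some $k$.*

*Type (A) is open and dense in the set of future complete data in $\mathcal U$.*

*Proof.* Since $L\notin2\pi\mathbb Z$, the operator $\Delta+1$ is invertible on $\Sigma$. It is the linearized mean curvature operator of $\{T=0\}$. So the development of $D$ has a nearby maximal slice, with data $(\gamma,k)$ and $k$ transverse-traceless. Put
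$$D_s=(u^4\gamma,\ u^{-2}k+su^4\gamma),\qquad-8\Delta u+R_\gamma u=|k|^2u^{-7}+(2-6s^2)u^5.$$
At Nariai the linearization of this equation is $-8(\Delta+1)$. The implicit function theorem gives a smooth family through $D_0=(\gamma,k)$, which tends to $D_s^0$ as $\mathcal U$ shrinks. It is transversal if $s_0$ is small.

Shrink $\mathcal U$ depending on $s_0$. By Lemma 5.1, all generators of $D_{\pm s_0}$ exit with sign $\pm$. For fixed $q$, each exit sign is an open condition on $s$. By Proposition 5.5 there is therefore exactly one value $s_*(q)$ with $V=\infty$. The exit is positive for $s>s_*(q)$ and negative for $s<s_*(q)$. The function $s_*$ has closed graph, so it is continuous in $q$ and $D$. Put
$$s_+=\max_\Sigma s_*,\qquad s_-=\min_\Sigma s_*.$$

Statements (1) and (3) follow from Proposition 4.3. At $s=s_+$ we have $\mathcal S_-=\emptyset$, so the solution is complete by Propositions 4.2 and 4.3. It has a non-exiting generator, which is extremal by Proposition 5.2. Statement (4) follows from Propositions 5.2 and 5.5.

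If $D$ is complete, then $s_+\le0$. So $D_s$ is of type (A) for every $s>0$. By Cauchy stability, these solutions induce data on the original slice that converge to $D$ as $s\to0$. Type (A) is open by the continuity of $V$. ∎

## 6. Perturbing the constraints and genericity

### 6.1. Constructing transversal families

Let $\mathcal C(\gamma,k)=(R_\gamma-|k|^2+(\operatorname{tr}k)^2-2,\ 2(\operatorname{div}k-d\operatorname{tr}k))$ be the constraint map on a closed manifold $\Sigma$. Let $D$ be a solution. We write $\mathcal C'$ and $\mathcal C''$ for the derivatives at $D$. For a connected open set $U$, let $\mathfrak k(U)$ be the kernel of $\mathcal C'^*$ on $U$. Its elements $X=(X^0,Y)$ are the Killing initial data. We use three standard facts.

- **(F1)** Killing initial data solve a linear system of finite type. They are determined by their $1$-jet at a point, and normalized sequences subconverge when the data converge.
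- **(F2)** Let $\mathbb L$ be the conformal Killing operator. The operator $(u,W)\mapsto\mathcal C'(u\gamma,\mathbb LW)$ is elliptic. Hence $\mathcal C'$ maps onto the annihilator of $\mathfrak k(\Sigma)$, and has a right inverse $\mathcal R$ with values of this form plus a smooth finite-rank part.
- **(F3)** [CS, CD] Let $U$ have smooth boundary. If $f$ is smooth, supported in a fixed compact subset of $U$ and orthogonal to $\mathfrak k(U)$, then $\mathcal C'h=f$ has a smooth solution supported in $\bar U$, depending continuously on $f$.

For $h\in\ker\mathcal C'$ supported in $U$, define $Q(h)\in\mathfrak k(U)^*$ by $Q(h)X=\frac12\int X\cdot\mathcal C''(h,h)$.

**Lemma 6.1.** *Let $U$ be a piece $\{|x-x_0|<5/2\}$ of a neck. There are finitely many $h_j\in\ker\mathcal C'$, with disjoint compact supports in $U$, such that every element of $\mathfrak k(U)^*$ has the form $\sum c_j^2Q(h_j)$ with all $c_j>0$.*

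*Proof.* We first show that no nonzero $X\in\mathfrak k(U)$ satisfies $X^0\ge|Y|$ everywhere. By (F1) it suffices to check this on Nariai, for $|x-x_0|\le2$. There the time and $x$-components of a Killing field at $t=0$ have sum $\mathsf p(x-1)$ and difference $-\mathsf p(x+1)$, for a quadratic polynomial $\mathsf p$. If both are nonnegative, $\mathsf p$ vanishes on an interval. Then $X^0=0$, and so $X=0$.

It follows that finitely many functionals $X\mapsto-(X^0+Y\cdot\nu)$, with unit vectors $\nu$ at distinct points of $U$, positively span $\mathfrak k(U)^*$. This is an open condition. So it suffices to approximate each of them by some $Q(h)$, with $h$ supported near the given point.

Choose a phase $\phi$, a cutoff $\alpha$, and a unit trace-free tensor $E$ with $E(\nabla\phi,\cdot)=0$. Put
$$h=\big(\lambda^{-1}\alpha E\cos\lambda\phi,\ \tfrac12\alpha|d\phi|E\sin\lambda\phi\big).$$
Then $\mathcal C'h$ is oscillatory of size $O(1)$. A properly supported parametrix for (F2) removes it up to $O(\lambda^{-\infty})$, by a correction that is smaller than $h$ by a factor $\lambda^{-1}$. The remainder is removed by (F3).

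Averaging the quadratic terms gives Isaacson's formula
$$Q(h)X\longrightarrow-\tfrac14\int\alpha^2|d\phi|\,\big(X^0|d\phi|-Y\cdot d\phi\big)\qquad(\lambda\to\infty).$$
Take $\nabla\phi=-\nu$ at the given point, concentrate $\alpha$ there, and normalize. ∎

**Lemma 6.2.** *Let $h_j\in\ker\mathcal C'$ have disjoint supports, and suppose that the $Q(h_j)$ span $\mathfrak k(\Sigma)^*$. Let $h=\sum c_jh_j$ with all $c_j>0$, and let $\mathcal C'h^{(2)}+\frac12\mathcal C''(h,h)=0$. Then there is a smooth curve of solutions*
$$D_s=D+s\sum c_j(s)h_j+s^2h^{(2)}+O(s^3),\qquad c_j(0)=c_j.$$
*If $\mathfrak k(\Sigma)=0$, every element of $\ker\mathcal C'$ is tangent to a smooth curve of solutions.*

*Proof.* Add a term $\mathcal Rf$ to $D+s\sum\tilde c_jh_j+s^2h^{(2)}$, and solve the constraints modulo $\mathfrak k(\Sigma)$ by the implicit function theorem. The solution is smooth by elliptic regularity, and $f=O(s^2|\tilde c-c|+|s|^3)$. After division by $s^2$, the remaining equations are
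$$\sum(\tilde c_j^2-c_j^2)Q(h_j)+O(s)=0.$$
Their derivative in $\tilde c$ is onto, so they have a solution $\tilde c=c+O(s)$. If $\mathfrak k(\Sigma)=0$, there are no remaining equations. ∎

**Lemma 6.3.** *Let $D\in\mathcal D(\Sigma)$, and suppose that $\Sigma$ contains a neck. Arbitrarily close to $D$ there are data lying on a smooth curve in $\mathcal D(\Sigma)$ that is transversal on the neck.*

*Proof.* Let $U_\pm=\{95<\pm x<100\}$. By Lemma 6.1, choose $h=\sum c_jh_j$, with wave packets in $U_+$ and $U_-$, such that $Q$ vanishes on both $\mathfrak k(U_\pm)$. By (F2) a suitable $h^{(2)}$ exists. Lemma 6.2 then gives a curve $D_s$.

We claim that $D_s$ has no Killing initial data on $U_\pm$ for small $s\ne0$. Otherwise, by (F1), normalized Killing initial data $X_s$ converge along a sequence to some nonzero $X\in\mathfrak k(U_\pm)$. For each $h_j$ supported in that collar,
$$0=\int X_s\cdot\mathcal C'_{D_s}h_j=2sc_j\,Q(h_j)X+o(s).$$
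As the $Q(h_j)$ span, $X=0$, which is a contradiction. Replace $D$ by such a $D_s$.

On the neck, the homogeneous mode solves the linearized constraints up to $O(\epsilon)$. Correct it by a variation of the conformal factor and a term $\mathbb LW$, with Dirichlet conditions. On $\{t=0\}$ in (2.1), the linearized conformal method is a triangular system with diagonal $(-8\Delta,\operatorname{div}\mathbb L)$. It is invertible, so the correction is $O(\epsilon)$.

Cut off the resulting solution in $U_\pm$, and remove the error by (F3). This is possible because $\mathfrak k(U_\pm)=0$. We obtain an element of $\ker\mathcal C'$ on $\Sigma$. Since also $\mathfrak k(\Sigma)=0$, it is tangent to a curve of solutions, and a short piece of this curve is transversal. ∎

### 6.2. Proof of the main results

We say that a development *has Nariai asymptotics* if it contains an infinite embedded tube of radius $2$, with acausal slices, on which $g-g_N$ and all its derivatives tend to zero as $t\to\infty$.

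By Cauchy stability, the development of a late slice of such a tube contains an arbitrarily good neck centred on the axis. The axis is an extremal observer of that neck. The same holds if the limit is a sufficiently slowly rotating Nariai metric. Theorem 1.1 is therefore contained in the following statement.

**Theorem 6.4.** *Let $\Sigma$ be a closed connected three-manifold. The data in $\mathcal D(\Sigma)$ whose development contains an $\epsilon/2$-neck with an extremal observer starting at $|x|\le1$ form a meagre set.*

*Proof.* Every point of a development is $\exp w$ for some $w\in\mathbb R\oplus T\Sigma$. Let $\mathfrak E$ be the set of pairs $(D,w)$ for which $\exp w$ is the starting point of an observer as in the statement. It is a subset of a separable metric space. By the Lindelöf property, it suffices to show that each $(D,w)\in\mathfrak E$ has a neighbourhood in $\mathfrak E$ whose projection to $\mathcal D(\Sigma)$ is nowhere dense.

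By Cauchy stability, the neck of $(D,w)$ persists, continuously, for $D'$ in a neighbourhood $\mathcal O$ of $D$. If $(D',w')\in\mathfrak E$ is close to $(D,w)$, its observer crosses this neck at $|x|\le2$, after a short extension to the past if necessary. So $D'$ belongs to the set $\mathcal X\subset\mathcal O$ of data with an extremal generator starting at $|x|\le5$. By §5.1, $\mathcal X$ is closed in $\mathcal O$.

Let $D'\in\mathcal O$. Its neck is compact, spacelike and acausal, so it extends to a smooth spacelike Cauchy surface $\Sigma_1$ [BS]. Apply Lemma 6.3 on $\Sigma_1$, and then Proposition 5.5. We obtain arbitrarily small perturbations of the data on $\Sigma_1$ with no extremal observer starting at $|x|\le10$. By Cauchy stability they induce arbitrarily small perturbations of $D'$ on $\Sigma$, and these lie outside $\mathcal X$. So $\mathcal X$ has empty interior. ∎

**Theorem 6.5.** *For every $L>0$ and every sufficiently small neighbourhood $\mathcal U$ of the Nariai data, the data with no extremal observer form an open and dense subset $\mathcal G\subset\mathcal U$. They are of type (A), (B$_k$) or (C), and the future complete ones are of type (A). For every $k_0$, data of type (B$_k$) with $k\ge k_0$ occur arbitrarily close to the Nariai data.*

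*Proof.* Density follows from Theorem 6.4 and the Baire property. Openness and the classification are Proposition 5.2. Types (B$_k$) and (C) are incomplete by Proposition 4.3.

For the last claim, take a late slice of exact Nariai. On it choose $2k_0$ disjoint necks $G_i$ in cyclic order, with a piece $U_i$ as in Lemma 6.1 between each consecutive pair. Let $h^{(2)}$ be $(-1)^i$ times the linearization of $D_s^0$, evolved to this slice, on the arc between $U_{i-1}$ and $U_i$. Interpolate between the two signs inside each $U_i$. Then $\mathcal C'h^{(2)}$ is supported in $\bigcup U_i$.

By Lemma 6.1, choose a sum $h$ of wave packets in the $U_i$ such that $\mathcal C'h^{(2)}+\frac12\mathcal C''(h,h)$ is orthogonal to each $\mathfrak k(U_i)$. By (F3), modify $h^{(2)}$ inside the $\bar U_i$ so that this expression vanishes. Lemma 6.2 now gives exact solutions $D_s$.

On $G_i$ the wave packets vanish, and the term of order $s^2$ is spherically symmetric. Therefore
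$$\epsilon_\Psi=O(s^3),\qquad-\rho=(-1)^ic\,s^2+O(s^3),\qquad c>0.$$
By Lemma 5.1, for small $s\neq0$ all generators from the central sphere of $G_i$ exit with sign $(-1)^i$. This persists under further small perturbations, so we may assume that the induced data on $\Sigma$ lie in $\mathcal G$. The exit sign then alternates at least $2k_0$ times around the circle. Hence the data are of type (B$_k$) with $k\ge k_0$. ∎
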